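\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Waves with definable damping]{Exact decay rates for waves with definable damping on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped wave equation on a flat two-torus, for an arbitrary bounded damping definable in an o-minimal structure. The damping may be discontinuous, may be supported in cusps, and may vanish to infinite order. The undamped geodesics form finitely many families, called gaps. We attach two lengths to each side of a gap, and show that they determine the growth of the resolvent up to a constant factor. In particular, we find the exact rate of energy decay for every subanalytic damping.
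\end{abstract}

\maketitle

\section{Introduction}

When some geodesics of a flat two-torus avoid the damping, the rate of energy decay depends on the damping in a delicate way. Anantharaman and L\'eautaud \cite{AL} showed that the rate is at least $t^{-1/2}$, and at most $t^{-1}$ when a whole strip is undamped. The problem of finding the exact rate has been solved in special cases. For dampings invariant in one direction and vanishing like a power, see \cite{AL}, \cite{St}, \cite{K1}, \cite{DK} in the case of a strip, and \cite{LL} in the case of a single geodesic. Exponential decay for polygonal dampings is characterized in \cite{BG}. The strongest decay estimates known to us for non-invariant dampings are those of Sun \cite{Su}, Kleinhenz \cite{K2}, and Datchev, Kleinhenz and Prouff \cite{DKP}. They require at least nine bounded derivatives, together with pointwise inequalities between the damping and its derivatives. Matching lower bounds are known for particular shapes (see \cite{Su}, \cite{AK}). For dampings vanishing to infinite order, the upper and lower bounds in \cite{K2} do not match, even in the invariant case.

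This paper solves the problem, at the level of the resolvent, for all bounded dampings definable in an o-minimal structure. No other hypothesis is made. The undamped geodesics form finitely many gaps, each of them a strip or a single closed geodesic. A wave of frequency $\la$ penetrates each side of a gap to some depth $d$, and is absorbed in a layer of some thickness $\de$. Both lengths are given by explicit integrals of the damping. We show that the gap contributes $\ell^3/\de$ to the norm of the resolvent, where $\ell$ is the width of the gap increased by the two depths, and $\de$ is the larger of the two thicknesses. Thus only the softer side of a strip matters, while the estimates cited above are governed by the harder one. The same formula describes the passage from a single geodesic to a strip, and shows that one undamped geodesic can force a decay slower than $1/t$. For subanalytic dampings it gives a complete answer for the energy: the decay is either exponential, or exactly a rational power of $t$ times a rational power of $\log t$. The results extend to the partially rectangular domains of Burq and Hitrik \cite{BH}.

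Our proof never differentiates the damping. Instead, we bound it from below on thin bands around definable arcs, and keep track of its size on each band and of the width of the band. This is a quantitative form of the orders and widths of arcs used by Birbrair, Fernandes, Gabrielov and Grandjean \cite{BFGG}. The multiplier attached to a band solves the same cohomological equation as in the averaging method of \cite{Su}. The use of semiclassical measures follows \cite{AL}, and the treatment of individual Fourier modes is close to \cite{BH} and \cite{BG}.

\section{Basic definitions}

We fix a flat torus $M=\R^2/\Gamma$ and an o-minimal structure over $\R$. We use freely cell decomposition, definable choice and the monotonicity theorem (see \cite{D}). In particular, a definable function of $x>0$ is $C^2$ and monotone for small $x$, and has a finite or infinite limit at $0$.

\begin{definition}
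A \emph{damping} is a bounded function $a\colon M\to[0,\infty)$, not almost everywhere zero, whose lift to a fundamental parallelogram is definable. Its \emph{decay rate} $r(t)$ is the supremum of $\|\nabla U(t)\|_{L^2}+\|\partial_tU(t)\|_{L^2}$ over the solutions of
\[
\partial_t^2U-\Delta U+a\,\partial_tU=0,\qquad \|(U,\partial_tU)|_{t=0}\|_{H^2\times H^1}\le1 .
\]
\end{definition}

For $\la>0$ the operator $P_\la=-\Delta+i\la a-\la^2$ is invertible \cite{AL}. We set $R(\la)=\|P_\la^{-1}\|_{L^2\to L^2}$. The decay rate is obtained from $R$ by the following result. It combines the comparison of $\la R(\la)$ with the resolvent of the generator \cite[Section 4]{AL} and the semigroup theorems of Gearhart--Pr\"uss and of \cite{BD}, \cite{BT}, \cite{RSS}.

\begin{theorem}\label{semigroup}
If $\la R(\la)$ is bounded for $\la\ge1$, the energy decays exponentially. If $\sup_{1\le\mu\le\la}\mu R(\mu)\asymp\la^p(\log\la)^q$ as $\la\to\infty$, with $p>0$, then $r(t)\asymp t^{-1/p}(\log t)^{q/p}$ as $t\to\infty$.
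\end{theorem}

Let $\omega$ be the set of points near which $a$ is bounded below by a positive constant. Since $a$ is continuous outside a closed set of dimension at most one, $a=0$ almost everywhere outside $\omega$, and the open set $\omega$ is not empty. A geodesic is \emph{undamped} if it does not meet $\omega$. As $\omega$ contains a disc, the undamped geodesics are closed and have finitely many directions.

For each such direction we use orthonormal coordinates $(x,y)$ in which its geodesics are the circles $\{x\}\times Y$, where $Y=\R/L\Z$. A function on $M$ becomes a function on $\R\times Y$ invariant under a translation $(x,y)\mapsto(x+L',y+L'')$. The average
\[
A(x)=\frac1L\int_Ya(x,y)\,dy
\]
has period $L'$.

\begin{definition}
A \emph{gap} is a connected component $I=[x_-,x_+]$, taken modulo $L'$, of the set of those $x$ for which $\{x\}\times Y$ is undamped. It is a \emph{strip} if $x_-<x_+$. A gap has two \emph{sides}, $x<x_-$ and $x>x_+$.
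\end{definition}

By definability, there are finitely many gaps in all. When we work on one side, we translate and reflect the coordinate $x$ so that this side becomes $x>0$. Then $A(x)>0$ for small $x>0$.

\begin{definition}\label{lengths}
For large $\la$, the \emph{depth} $d=d(\la)$ and the \emph{thickness} $\de=\de(\la)$ of a side are defined by
\[
\la\int_0^d(d-x)A(x)\,dx=1,\qquad \la\de\int_0^dA(x)\,dx=1 .
\]
For a gap $I$ whose sides have depths $d_\pm$ and thicknesses $\de_\pm$, let $I^*=[x_--d_-,\,x_++d_+]$. We set
\[
\ell_I=|I^*|,\qquad \de_I=\max(\de_-,\de_+),\qquad \rho_I=\ell_I^3/\de_I .
\]
\end{definition}

\noindent{\bf Notation.} We write $\|\cdot\|$ for the norm of $L^2(M)$, and $\|\cdot\|_S$ for the $L^2$ norm on a set $S$. For an interval $X$ and a function of $(x,y)$, the norm $\|\cdot\|_X$ is taken on $X\times Y$. The positive constants $c,C$ and those in $\ls$, $\asymp$ may depend on $M$ and $a$, but not on $\la$ or on the functions being estimated. The frequency $\la$ is always large.

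\section{Main theorem}

\begin{theorem}\label{main}
Let $a$ be a damping, and let
\[
\rho(\la)=\frac1\la+\sum_I\frac{\ell_I(\la)^3}{\de_I(\la)},
\]
where the sum is over all gaps. There is a constant $C$ such that, for all large $\la$,
\[
R(\la)\le C\rho(\la)\qquad\text{and}\qquad\sup_{\la\le\mu\le\la+C}R(\mu)\ge C^{-1}\rho(\la).
\]
\end{theorem}

The proof is completed in Section \ref{sec:proof}. We work with $u\in H^2(M)$ and $f,g\in L^2(M)$ such that
\begin{equation}\label{eq}
-(\Delta+\la^2)u=F=f+(\la a)^{1/2}g,
\end{equation}
and we set $D=\|g\|+\|(\la a)^{1/2}u\|$. The equation $P_\la u=f$ is the case $g=-i(\la a)^{1/2}u$. In that case $\|(\la a)^{1/2}u\|^2=\Im\int f\bar u$, so that
\begin{equation}\label{dissip}
D^2\le4\|f\|\,\|u\| .
\end{equation}

Fix the direction of a gap. We expand $u=\sum u_k(x)e_k(y)$, where $e_k=L^{-1/2}e^{iky}$ and $k\in(2\pi/L)\Z$, and similarly for $f$ and $F$. Then
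\[
-u_k''-E_ku_k=F_k,\qquad E_k=\la^2-k^2 .
\]
Translation by $L'$ multiplies $u_k$ by a constant of modulus one, and $\|u_k\|$ denotes the norm over one period. Let $j_k=\bigl||k|-\la\bigr|$. A mode $k$ is called \emph{resonant} if $j_k\le1$. The number of resonant modes is bounded, and every mode satisfies $|E_k|\ge\la j_k$. Since $a$ is bounded, and by the Cauchy--Schwarz inequality in $y$,
\begin{equation}\label{source}
\|F\|\ls\|f\|+\la^{1/2}D,\qquad |F_k(x)-f_k(x)|\le(\la A(x))^{1/2}\|g(x,\cdot)\|_Y .
\end{equation}
Integration by parts over a period gives
\begin{equation}\label{elliptic}
\|u_k\|\le\la^{-1}\|F_k\|\quad\text{if $k$ is not resonant and }E_k<0 .
\end{equation}

\begin{lemma}\label{ode}
Let $X'\subset X$ be intervals with $s=|X|\ls|X'|$. Let $-h''-Eh=G$ on $X$, where $E\ge-16s^{-2}$, and let $\tau=(s^{-1}+|E|^{1/2})^{-1}$. Then
\[
s^{1/2}\sup_X\,(|h|+\tau|h'|)\ls\|h\|_{X'}+s\tau\|G\|_X .
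\]
\end{lemma}

\begin{proof}
We rescale so that $s=1$. By variation of constants, the solution with zero Cauchy data at an end of $X$ satisfies $|h|+\tau|h'|\ls\tau\|G\|_X$. Hence we may assume that $G=0$. For bounded $E$ the estimate follows by compactness. For large $E$ we have $h=c_+e^{i\sqrt Ex}+c_-e^{-i\sqrt Ex}$ and $\|h\|_{X'}\asymp|c_+|+|c_-|$.
\end{proof}

\section{Bands}

\begin{definition}
A \emph{band} of \emph{width} $w\in(0,L/4]$ over an interval $X$ of length $s\le1$ is a set
\[
H=\{(x,y)\in X\times Y:\ |y-\theta(x)|<w\},
\]
where $\theta$ is a $C^2$ function with $|\theta'|\le3/s$ and $|\theta''|\le9/s^2$.
\end{definition}

The next lemma contains all that the rest of the proof needs from definability.

\begin{lemma}\label{structure}
For each side there are $s_0>0$ and an increasing $C^1$ function $\sigma$ on $(0,s_0]$, with $0<\sigma(x)\le x$, having the following properties.
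\begin{enumerate}
\item Either $\sigma(x)=x$, and the side is said to be of \emph{finite order}, or $\sigma'(x)\to0$ as $x\to0$ and $A\le C_N\sigma^N$ for every $N$, and the side is said to be \emph{flat}.
\item $A(x)\ls e^{-c(x'-x)/\sigma(x')}A(x')$ for $0<x\le x'\le s_0$.
\item Let $X=(x,x+s)\subset(0,s_0)$ with $s\le3\sigma(x)$. Then $A\asymp A(x)$ on $X$. For every $u\in L^2(X\times Y)$ there is a band $H$ over $X$, of width $w\gs A(x)$, such that
\[
w^{-1}\|u\|_H^2\ls A(x)^{-1}\|a^{1/2}u\|_X^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For small $x>0$, finitely many definable graphs divide $[0,L]$ into intervals on which $a(x,\cdot)$ is monotone, in a sense independent of $x$. Let $\theta_i(x)$ be the end of the $i$-th interval near which $a$ is larger. Let $\varphi_i(x,t)$ be the value of $a$ at the point of this interval at distance $t$ from $\theta_i(x)$, and let $\varphi_i(x,t)=0$ if there is no such point. The function $\varphi_i$ is definable, bounded, and nonincreasing in $t$. Thus
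\begin{equation}\label{dyadic}
A(x)=\frac1L\sum_i\int_0^L\varphi_i(x,t)\,dt\asymp\sum_i\sum_{t\in2^{\Z}}t\varphi_i(x,t).
\end{equation}
Since $\theta_i$ is bounded, the limit of $x\theta_i'$ at $0$ is zero. The same argument applied to $x\theta_i'$ gives $x^2\theta_i''\to0$. So $\theta_i$ satisfies the derivative bounds required of a band over any $X$ as in (3).

The function $A$ need not be definable, and we compare it with the definable function
\[
V(x)=\max_i\,\sup_{t>0}\,t\varphi_i(x,t).
\]
By \eqref{dyadic}, $V\ls A\ls V\log(2+1/V)$. If $V$ has a positive limit at $0$, then $\varphi_i(x,t_0)\ge c$ for some $i$, some $t_0>0$ and all small $x$. The lemma then holds with $\sigma(x)=x$ and a single band. So we assume that $V\to0$, and then $V'>0$ near $0$.

Call a pair $(i,t)$ \emph{relevant} at $x$ if $t\varphi_i(x,t)\ge V(x)^2$. The other pairs contribute $O(V^2\log(1/V))=o(A)$ to the sum in \eqref{dyadic}, and may be omitted from it.

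\smallskip
\noindent\emph{Claim.} Let $K\ge2$, and let $x$ be small enough, depending on $K$. Suppose that $(i,t)$ is relevant at $x$ and that $q=V(x')/V(x)\in[K^{-1},K]$. Then there is $t'\in[K^{-3}t,K^3t]$ such that
\[
t'\varphi_i(x',t')\ge\min(q^{1/2},q^3)\,t\varphi_i(x,t).
\]

Here $x'$ ranges over a fixed interval $(0,s_0)$ on which $V'>0$. If the claim fails, definable choice gives an index $i$ and a definable function $t(x)$ for which it fails at every small $x$. Let $\psi(x)=t(x)\varphi_i(x,t(x))$. Then $V^2\le\psi\le V$ and $V^2\ls t\le L$. The quotients $(\log\psi)'/(\log V)'$ and $(\log t)'/(\log V)'$ are definable, so they have limits at $0$. By l'H\^opital's rule these limits belong to $[1,2]$ and $[0,2]$, respectively. Hence, near $0$,
\[
\tfrac12(\log V)'\le(\log\psi)'\le3(\log V)',\qquad|(\log t)'|\le3(\log V)' .
\]
Integrating from $x$ to $x'$, we see that $t'=t(x')$ has the required properties. This contradiction proves the claim.

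\smallskip
For fixed $i$ and dyadic $t$, the intervals $(t'/2,t')$ overlap at most $O(\log K)$ times. Therefore
\[
A(x')\gs\min(q^{1/2},q^3)(\log K)^{-1}A(x),
\]
with a constant independent of $K$. It follows that $A(x')\asymp A(x)$ when $q\asymp1$, and that $A(x')\ge2A(x)$ when $q$ equals a large fixed constant. By iteration,
\begin{equation}\label{AV}
A(x)\ls\bigl(V(x)/V(x')\bigr)^cA(x')\qquad(x\le x').
\end{equation}

If $xV'/V$ has a finite limit, we set $\sigma(x)=x$, and (2) follows from \eqref{AV}. Otherwise we set $\sigma=V/V'$. This function is definable, positive and $o(x)$, so it is increasing and $\sigma'\to0$. For each $N$ we have $V^{1/N}=o(x)$, hence $V^{1/N}/\sigma=N(V^{1/N})'\to0$. As $A\ls V^{1/2}$, this proves (1). Property (2) follows from \eqref{AV} and from $\log(V(x')/V(x))=\int_x^{x'}\sigma^{-1}\ge(x'-x)/\sigma(x')$.

In both cases $V$ varies by at most a fixed factor $K$ on an interval $X$ as in (3). So $A\asymp A(x)$ on $X$. For a dyadic pair $(i,t)$ relevant at $x$, let $H_{i,t}$ be the set of points over $X$ in the $i$-th interval whose distance from $\theta_i$ is between $K^{-3}t/2$ and $K^{-3}t$. By the claim and the monotonicity of $\varphi_i$, these sets are disjoint bands of widths $K^{-3}t/4$, and $a\ge K^{-6}\varphi_i(x,t)$ on $H_{i,t}$. Since $a$ is bounded, the pairs with $t\le cA(x)$ may also be omitted from \eqref{dyadic} when $c$ is small. For the remaining pairs,
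\[
\sum\varphi_i(x,t)\|u\|^2_{H_{i,t}}\ls\|a^{1/2}u\|^2_X,\qquad\sum t\varphi_i(x,t)\gs A(x).
\]
Hence one of the bands $H_{i,t}$ satisfies (3).
\end{proof}

We take the same small $s_0$ for all sides. For $x\le s_0/2$, let $X_x$ be the interval of length $\sigma(x)$ centered at $x$. The function $\sigma$ varies by a bounded factor on $X_x$, and Lemma \ref{structure}(3) applies to $X_x$. Any compact subinterval of $(0,s_0/2]$ is covered by the middle thirds of a family of intervals $X_x$, centered in it, with bounded overlap.

\begin{lemma}\label{scales}
For each side we have $\la^{-1/2}\ls\de\le d\to0$, $\de\asymp\sigma(d)$, $\la\de^2A(d)\asymp1$, and
\begin{equation}\label{inside}
\la A(x)\ls\de^{-2}e^{-c(d-x)/\de}\qquad(0<x\le d).
\end{equation}
For a flat side, $\la^{-1}\le C_N\de^N$ for every $N$. The functions $d$ and $\de$ are continuous, and vary by bounded factors on $[\la,2\la]$.
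\end{lemma}

\begin{proof}
Let $\Phi(d)=\int_0^d(d-x)A(x)\,dx$, so that $\la\Phi(d)=1$ and $\de=\Phi(d)/\Phi'(d)\le d$. Parts (2) and (3) of Lemma \ref{structure} give $\Phi\asymp\sigma^2A$ and $\Phi'\asymp\sigma A$. Together with that lemma and the boundedness of $A$, this proves everything except the last assertion. Let $\la\le\mu\le2\la$. The values of $\sigma^2A$ at $d(\mu)\le d(\la)$ are comparable. Since $\sigma$ is increasing and $A(d(\mu))\ls A(d(\la))$, so are the values of $\sigma$. Finally, the convexity of $\Phi$ gives $d(\la)-d(\mu)\le\de(\mu)\le d(\mu)$.
\end{proof}

We now show that a band observes the waves which cross it almost vertically. Fix a real $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\int\zeta^2=1$. For a band of width $w$, let $\gamma$ be the smooth function on $Y$ such that
\begin{equation}\label{gamma}
\gamma'(y)=L^{-1}-w^{-1}\zeta(y/w)^2\quad(|y|\le L/2),\qquad\gamma(L/2)=0 .
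\end{equation}
Then $|\gamma|\le1$.

\begin{lemma}\label{band}
Let $H$ be a band of width $w$ over an interval $X$ of length $s$, and let $X'$ be the middle third of $X$. Let $F=-(\Delta+\la^2)u$ and $w^{-1}\le J\le\la s^2$. Then, for every fixed $N$,
\[
\sum_{j_k\le J}\|u_k\|^2_{X'}\ls\frac{\|u\|_H^2}{w}+\frac{\|F\|_X^2}{\la^2}+\frac{J}{\la s^2}\sum_k\Bigl(1+\frac{j_k}J\Bigr)^{-N}\|u_k\|_X^2 .
\]
\end{lemma}

\begin{proof}
All norms without subscript in this proof are taken over $X$. Note that $1\ls J\le\la$. Let $v$ be the convolution of $u$, in the variable $y$, with $J\zeta(Jy)^2e^{i\la y}$. Then $v_k=m((k-\la)/J)u_k$, where $m$ is a Schwartz function with $|m|\ge\cos\frac12$ on $[-1,1]$. We set
\[
v_1=v_y-i\la v,\qquad G=-(\Delta+\la^2)v,\qquad Q=\frac{|v_1|}\la+\frac{|v_x|}{\la s}.
\]
Clearly $\|G\|\le\|F\|$. Let $\chi\in C_c^\infty(X)$ be equal to $1$ on $X'$, with $0\le\chi\le1$, $|\chi'|\ls s^{-1}$ and $|\chi''|\ls s^{-2}$. Let
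\[
p=\chi^2\gamma(y-\theta(x)),\qquad\psi=\chi\,\zeta\bigl((y-\theta(x))/w\bigr).
\]
Then $p_y=\chi^2/L-\psi^2/w$ and $|p_x|\ls(\chi+\psi^2/w)/s$. Integration by parts gives $\Im\int pG\bar v=\Im\int\bar v\,\nabla p\cdot\nabla v$. Since $\Im(\bar vv_y)=\la|v|^2+\Im(\bar vv_1)$, we obtain
\[
\|\chi v\|^2\ls w^{-1}\|\psi v\|^2+\int(\chi+\psi^2/w)\,|v|\,Q+\la^{-1}\|\chi v\|\,\|F\|,
\]
and hence
\begin{equation}\label{flux}
\|\chi v\|^2\ls w^{-1}\bigl(\|\psi v\|^2+\|\psi Q\|^2\bigr)+\|Q\|^2+\la^{-2}\|F\|^2 .
\end{equation}

Since $1/J\le w$, the values of $v$ on the support of $\psi$ depend only on $u|_H$. By Young's inequality,
\[
\|\psi v\|\ls\|u\|_H,\quad\|\psi v_1\|\ls J\|u\|_H,\quad\|\psi(v_{yy}+\la^2v)\|\ls\la J\|u\|_H .
\]
We have $|\psi_x|\ls(sw)^{-1}\le\la s$ and $v_{xx}=-G-v_{yy}-\la^2v$. Integration by parts in $x$ gives
\[
\|\psi v_x\|^2\ls\|\psi_xv\|^2+\|\psi v\|\,\|\psi v_{xx}\|\ls(\la s)^2\|u\|_H^2+\|u\|_H\|F\| .
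\]
As $w^{-1}(\la s)^{-2}\le\la^{-1}$, the first term on the right of \eqref{flux} is $\ls w^{-1}\|u\|_H^2+\la^{-2}\|F\|^2$.

It remains to estimate $\|Q\|$. Let $n_k=1+|k-\la|/J$. Then $|E_k|\ls n_k^2\la J$ and $s^{-2}\ls\la J$. The interpolation inequality on $X$ gives
\[
\|u_k'\|^2\ls s^{-2}\|u_k\|^2+\|u_k\|\,\|u_k''\|\ls n_k^2\la J\|u_k\|^2+(\la J)^{-1}\|F_k\|^2 .
\]
Also $(k-\la)^2/\la^2\le n_k^2J/(\la s^2)$. By the rapid decay of $m$,
\[
\|Q\|^2\ls\frac J{\la s^2}\sum_kn_k^{-N}\|u_k\|^2+\la^{-2}\|F\|^2 .
\]
Since $|k-\la|\ge j_k$, this proves the estimate for the modes with $|k-\la|\le J$. The modes with $|k+\la|\le J$ are treated by applying it to $\bar u$.
\end{proof}

\section{The absorbing layer}

For a side of thickness $\de$ and a solution of \eqref{eq}, we set
\[
B=\de D+\de^2(\|f\|+\|u\|).
\]
Note that $\de^{-1/2}B$ is increasing in $\de$. By \eqref{source} and Lemma \ref{scales},
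\begin{equation}\label{FB}
\la^{-1}\|F\|\ls\de\la^{-1/2}\|F\|\ls B .
\end{equation}

\begin{proposition}\label{layer}
Fix $K\ge1$. For each side and each resonant mode $k$,
\[
\|u_k\|_{(d-\de,\,Kd)}\le C_KB .
\]
\end{proposition}

\begin{proof}[Proof for a flat side]
Let $\Theta=\|u\|+\|f\|+D$. Then $\|F\|\ls\la^{1/2}\Theta$. Since $|E_k|\ls\la$, integration by parts over a period gives $\|u_k'\|\ls\la^{1/2}\Theta$.

Let $X=X_x$ with $d-\de\le x\le Kd$. By Lemmas \ref{structure} and \ref{scales}, $|X|\gs\de$ and $A\gs A(d)$ on $X$. Hence there is a band $H$ over $X$ with
\[
w^{-1}\ls\la\de^2,\qquad w^{-1}\|u\|_H^2\ls\de^2\|(\la a)^{1/2}u\|_X^2 .
\]
Let $\chi$ be as in the proof of Lemma \ref{band}. We set $\phi=\chi^2u_k$ and $\Psi=\phi(x)\gamma(y-\theta(x))e_k(y)$. Then
\[
(\Delta+\la^2)\Psi=\bigl[(2ik\phi-2\phi'\theta'-\phi\theta'')\gamma'+(\phi''+E_k\phi)\gamma+(1+\theta'^2)\phi\gamma''\bigr]e_k .
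\]
The norms of $\phi'\theta'$, $\phi\theta''$ and $\phi''+E_k\phi$ are $\ls\de^{-1}\la^{1/2}\Theta$. The function $(1+\theta'^2)\gamma''$ is supported in $H$ and is $O(\de^{-2}w^{-2})=O(\la/w)$. By \eqref{gamma}, we can therefore write
\[
(\Delta+\la^2)\Psi=2ikL^{-1}\phi e_k+\Psi_1+\Psi_2,
\]
where $\Psi_2$ is supported in $H$ and
\[
\|\Psi_1\|\ls\de^{-1}\la^{1/2}\Theta,\qquad\|\Psi_2\|\ls w^{-1/2}\bigl(\la\|\chi u_k\|+\de^{-1}\la^{1/2}\Theta\bigr).
\]
The scalar product of $u$ with $(\Delta+\la^2)\Psi$ equals $-\int F\bar\Psi=O(\la^{1/2}\Theta^2)$. We divide by $|k|\asymp\la$ and absorb the factor $\|\chi u_k\|$ on the right. This gives
\[
\|\chi u_k\|^2\ls w^{-1}\|u\|_H^2+\de^{-1}\la^{-1/2}\Theta^2 .
\]
Summing over $O(1/\de)$ intervals with bounded overlap, we get
\[
\|u_k\|^2_{(d-\de,Kd)}\ls\de^2D^2+\de^{-2}\la^{-1/2}\Theta^2 .
\]
This is $\ls B^2$, because $\la^{-1/2}\ls\de^6$ for a flat side.
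\end{proof}

\begin{proof}[Proof for a side of finite order]
Now $d\asymp\de$. By Lemma \ref{structure}(3) and the boundedness of $A$, there is $b\ge1$, the same for all sides of finite order, such that $A(x')\ls(x'/x)^bA(x)$ whenever $0<x\le\min(x',s_0)$. Together with \eqref{inside}, this gives $\la\ls\de^{-2-b}$ and
\begin{equation}\label{growth}
\la A(x)\ls\de^{-2}(1+|x|/\de)^b
\end{equation}
for all $x>0$. Hence, by \eqref{source},
\begin{equation}\label{Fk}
\|F_k\|_{(0,t)}\ls\de^{-2}(t/\de)^{b+1}B\qquad(t\ge\de).
\end{equation}

Call the side \emph{exceptional}, for the given $\la$, if the gap is a point and the opposite side is of finite order with thickness $\de_*<\de$. For a side which is not exceptional, \eqref{growth} holds for almost all $x<0$ as well. Indeed, if the gap is a strip or the opposite side is flat, then $A(x)\ls|x|^b$ for $x<0$. In the remaining case we apply \eqref{growth} to the opposite side. So \eqref{Fk} holds on $(-t,t)$ for such a side. We run the following argument first for the sides which are not exceptional. When we come to an exceptional side, the proposition is then known for the opposite one.

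\smallskip
\noindent\emph{Step 1.} Let $m=b+3$ and $\de\le s\le s_0/4$. We show that, for any set $S$ of modes,
\begin{equation}\label{doubling}
\sum_{k\in S}\|u_k\|^2_{(0,4s)}\ls\sum_{k\in S}\|u_k\|^2_{(2s,3s)}+(s/\de)^{2m}B^2 .
\end{equation}
For the non-resonant modes with $E_k<0$ we use \eqref{elliptic} and \eqref{FB}. For those with $E_k>0$, Lemma \ref{ode} gives the error $s\la^{-1/2}\|F_k\|$, and we use \eqref{FB} again. For a resonant mode with $E_k\ge-s^{-2}$, the same lemma gives the error $s^2\|F_k\|_{(0,4s)}$, and we use \eqref{Fk}.

There remain the resonant modes with $E_k=-\alpha^2$, $\alpha>1/s$. Since $u_k$ is bounded on $\R$, it is the convolution of $F_k$ with $(2\alpha)^{-1}e^{-\alpha|x|}$. If the side is not exceptional, this gives
\[
\sup_{(0,4s)}|u_k|\ls s\int e^{-|x'|/s}|F_k(x')|\,dx'\ls s^{-1/2}(s/\de)^mB .
\]
If it is exceptional, let $B_*$ be the quantity $B$ of the opposite side. The proposition for that side gives a point $z<0$ with $|z|\ls\de_*$ and $|u_k(z)|\ls\de_*^{-1/2}B_*$. On $(z,\infty)$, the function $u_k$ is the sum of $u_k(z)e^{-\alpha(x-z)}$ and the integral of $F_k$ against the Dirichlet Green function. This Green function is at most $\min(x'-z,(2\alpha)^{-1}e^{-\alpha|x-x'|})$. The integral over $x'>0$ is estimated as before. The integral over $(z,0)$ is $\ls\de_*^{3/2}\|F_k\|_{(z,0)}\ls\de_*^{-1/2}B_*$. Since $\de_*^{-1/2}B_*\le\de^{-1/2}B$, we obtain \eqref{doubling} in this case too.

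\smallskip
\noindent\emph{Step 2.} Let $0<\ep<1$, and set
\[
J(s)=\ep^2\la s^2,\qquad Z(s)=\sum_{j_k\le J(s)}\|u_k\|^2_{(0,4s)} .
\]
For $Kd\le s\le s_0/4$, Lemma \ref{structure} gives a band over $(s,4s)$ with $w\gs A(d)\asymp(\la\de^2)^{-1}$ and $w^{-1}\|u\|_H^2\ls\de^2D^2$. Increasing $K$, depending on $\ep$, we may assume that $J(s)\ge\max(1,w^{-1})$. We apply Lemma \ref{band} with $N=m+1$, and then \eqref{doubling}. Grouping the modes according to the least $n\ge0$ with $j_k\le J(2^ns)$, we get
\[
Z(s)\le C(s/\de)^{2m}B^2+C\ep^2\sum_{n\ge0,\ 2^ns\le s_0/4}4^{-(m+1)n}Z(2^ns).
\]
The modes with larger $n$ contribute $O(s^4\|u\|^2)$, which is included in the first term. The constant $C$ does not depend on $\ep$ or $K$.

Let $Z^*$ be the supremum of $(s/\de)^{-2m}Z(s)$ over $Kd\le s\le s_0/4$. It is finite, and $Z^*\le CB^2+2C\ep^2Z^*$. We fix $\ep$ with $4C\ep^2\le1$. Then $Z(Kd)\le C_KB^2$, and the sum $Z(Kd)$ contains all resonant modes.
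\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $I$ be a gap. We write $I^*=[z_-,z_+]$, $\ell=\ell_I$, and $B_I=\max(B_-,B_+)$, where $B_\pm$ correspond to the two sides. Let $k$ be resonant with $E_k\ge0$. By Proposition \ref{layer}, \eqref{source}, \eqref{inside}, and Lemma \ref{ode} on the interval $(d-\de,d)$ of each side,
\begin{equation}\label{cauchy}
|u_k(z_\pm)|+\frac{|u_k'(z_\pm)|}{\de_\pm^{-1}+E_k^{1/2}}\ls\de_\pm^{-1/2}B_\pm .
\end{equation}
For every mode, $F_k=f_k$ almost everywhere on $I$. On each side, \eqref{source} and \eqref{inside} give
\begin{equation}\label{moments}
\int_0^d(d-x)^n|F_k-f_k|\,dx\ls\de^{n-1/2}D\qquad(n=0,1).
\end{equation}

\begin{lemma}\label{gap}
If $k$ is resonant, then $\|u_k\|_{I^*}\ls\rho_I^{1/2}D+\rho_I\|f\|+\de_I^{1/2}\|u\|$.
\end{lemma}

\begin{proof}
Since $\de_I\le\ell\ls1$ and $\ell^2\le\rho_I$, it is enough to prove that
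\begin{equation}\label{gapbound}
\|u_k\|_{I^*}\ls(\ell/\de_I)^{3/2}B_I+\ell^2\|f\| .
\end{equation}
Suppose that $E_k\ge0$ and, say, $\de_I=\de_+$. We solve the equation for $u_k$ starting from $z_+$. By \eqref{cauchy}, the homogeneous part is $O(\ell\de_I^{-3/2}B_I)$ on $I^*$. The kernel in the variation of constants formula is at most $x'-x\le x'-z_-$ in absolute value. So $f_k$ contributes $O(\ell^{3/2}\|f\|)$. By \eqref{moments}, $F_k-f_k$ contributes $O((\ell\de_+^{-1/2}+\de_-^{1/2})D)$. These pointwise bounds imply \eqref{gapbound}.

Suppose that $E_k<0$. Proposition \ref{layer} controls $u_k$ on the two end intervals of $I^*$ of lengths $\de_\pm$. In each of them it gives a point at which $|u_k|\ls\de_I^{-1/2}B_I$. Between these two points we use the maximum principle and the Dirichlet Green function, which is at most the distance from $x'$ to $\partial I^*$. By \eqref{moments}, $|u_k|\ls\de_I^{-1/2}B_I+\ell^{3/2}\|f\|$ there, and \eqref{gapbound} follows.
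\end{proof}

\begin{proposition}\label{apriori}
Every solution of \eqref{eq} satisfies $\|u\|\ls\rho\|f\|+\rho^{1/2}D$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of solutions with
\[
\la\to\infty,\qquad\|u\|=1,\qquad\rho\|f\|\to0,\qquad\rho D^2\to0 .
\]
Since $\rho\ge1/\la$, we have $\|a^{1/2}u\|\to0$ and
\begin{equation}\label{small}
\la^{-2}\|F\|^2\le\rho\la^{-1}\|F\|^2\ls\rho^2\|f\|^2+\rho D^2\to0 .
\end{equation}
Thus $(\Delta+\la^2)u=o(\la)$ in $L^2$. By \cite[Chapter 5]{Z}, a subsequence has a semiclassical measure $\nu$, which is a probability measure on the unit cotangent bundle, invariant under the geodesic flow. It vanishes over $\omega$, so it is carried by the undamped geodesics. Hence the geodesics of some gap $I$ have positive measure.

Let $s_1=s_0/2$, and let $U$ be the $s_1$-neighborhood of $I$. We show that for each $\ep\in(0,1)$ there is $\eta>0$ such that
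\begin{equation}\label{goal}
\limsup\sum_{j_k\le\eta\la}\|u_k\|_U^2\le C\ep^2,
\end{equation}
with $C$ independent of $\ep$. The left side is at least the measure of the geodesics of $I$, so this is a contradiction.

Consider one side, and let $J(x)=\ep^2\la\sigma(x)^2$. There is $K=K(\ep)\ge2$ such that, for large $\la$ and $Kd\le x\le s_1$, the band over $X_x$ given by Lemma \ref{structure} satisfies $J(x)\ge\max(1,w^{-1})$. Indeed, $\la\sigma(x)^2A(x)\gs K^2$ for a side of finite order, and $\la\sigma(x)^2A(x)\gs e^{cd/\sigma(2d)}\to\infty$ for a flat side. Choose $\eta$ so that $\eta\la\le J(s_1/3)$ on both sides. For a mode with $j_k\le\eta\la$, let $x_k\le s_1/3$ be the least $x\ge Kd$ such that $j_k\le J(x)$.

We cover $[Kd,s_1]$ by the middle thirds of intervals $X_x$ with bounded overlap, apply Lemma \ref{band} to each of them with $J=J(x)$, and add the results. An interval $X_x$ which meets $(2x_k,s_1)$ has $x\ge x_k$. Since $A(x)\gs A(d)$ and $\de^2\le d^2\le\rho$, we get
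\begin{equation}\label{outer}
\sum_{j_k\le\eta\la}\|u_k\|^2_{(2x_k,s_1)}\ls\de^2D^2+\la^{-2}\|F\|^2+\ep^2=\ep^2+o(1).
\end{equation}
It remains to estimate each mode on $I$ and on the interval $(0,2x_k)$ of each side.

For a resonant mode we have $x_k=Kd$. Its norm on these intervals tends to zero by Proposition \ref{layer} and Lemma \ref{gap}. The non-resonant modes with $E_k<0$ contribute $o(1)$, by \eqref{elliptic} and \eqref{small}. For a non-resonant mode with $E_k>0$, Lemma \ref{ode} gives
\[
\|u_k\|_{(0,2x_k)}\ls\|u_k\|_{(2x_k,3x_k)}+x_k(\la j_k)^{-1/2}\|F_k\| .
\]
Here $x_kj_k^{-1/2}\le C_\ep d$. This is clear if $x_k=Kd$. Otherwise $j_k=J(x_k)$, and $x_kj_k^{-1/2}=\ep^{-1}\la^{-1/2}x_k/\sigma(x_k)$. For a side of finite order we use $\la^{-1/2}\ls d$. For a flat side we use $\sigma(x_k)\gs\de$ and $\la^{-1/2}\ls\de^2$. By \eqref{small} and \eqref{outer}, these modes contribute $O(\ep^2)+o(1)$ on the two sides. Finally, if $I$ is a strip, Lemma \ref{ode} gives for the same modes
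\[
\|u_k\|_I\ls\|u_k\|_{(2s_1/3,\,s_1)}+\la^{-1/2}\|F_k\| .
\]
In this case $\rho\gs1$, and \eqref{small} and \eqref{outer} apply again. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound follows from Proposition \ref{apriori} and \eqref{dissip}.

For the lower bound it is enough to treat each term of $\rho$ separately. Applying $P_\la$ to an eigenfunction of frequency $\la+O(1)$, we see that $R(\la)\gs1/\la$. Let $I$ be a gap. The function $\mu\mapsto(\mu^2-\pi^2\ell_I(\mu)^{-2})^{1/2}$ is continuous, and it equals $\mu+O(1)$ because $\ell_I\gs\mu^{-1/2}$. Hence it takes a value $k\in(2\pi/L)\Z$ at some $\mu\in[\la,\la+C]$. By Lemma \ref{scales}, $\rho_I(\mu)\asymp\rho_I(\la)$. So we may assume that $E_k=\pi^2/\ell^2$ for some $k>0$, and we have to show that $R=R(\la)\gs\rho_I$.

Let $\phi$ be a real function supported in $I^*$, with $\|\phi\|=1$. We set $f=\phi(x)\sin ky$ on $I^*\times Y$, $f=0$ on the rest of $M$, and $u=P_\la^{-1}f$. Then
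\begin{equation}\label{test}
\Bigl|\int f_k\phi\,\Bigr|\asymp\|f\|\asymp1,\qquad\|u\|\ls R,\qquad D\ls R^{1/2}.
\end{equation}

First we take for $\phi$ a rescaled smooth bump supported in the interval $(d-\de,d)$ of the side with $\de=\de_I$. Since
\[
\int f_k\phi=-\int u_k(\phi''+E_k\phi)-\int(F_k-f_k)\phi,
\]
\eqref{moments} gives $1\ls\de_I^{-2}R+\de_I^{-1}R^{1/2}$. Thus $R\gs\de_I^2$. This is sufficient when $\de_I\ge c_0\ell$, for any fixed $c_0>0$.

Now let $\de_I<c_0\ell$. If $c_0$ is small then $k$ is resonant, because $j_k\le E_k/\la\ls c_0^2$. We take $\phi=(2/\ell)^{1/2}\sin(\pi(x-z_-)/\ell)$ on $I^*$. Then $\phi''+E_k\phi=0$ on $I^*$, and integration by parts gives
\[
\Bigl|\int F_k\phi\,\Bigr|\ls\ell^{-3/2}\bigl(|u_k(z_-)|+|u_k(z_+)|\bigr).
\]
Also $|\phi(x)|\ls\ell^{-3/2}\operatorname{dist}(x,\partial I^*)$. By \eqref{cauchy}, \eqref{moments} and \eqref{test},
\[
1\ls\ell^{-3/2}\de_I^{-1/2}B_I\ls(R/\rho_I)^{1/2}+c_0^{3/2}+R/\rho_I .
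\]
For small $c_0$ this implies $R\gs\rho_I$, and the theorem is proved.
\end{proof}

\section{Computation of decay rates}

Suppose that the o-minimal structure is polynomially bounded, with field of exponents $\mathbb F$. For semialgebraic and subanalytic dampings, $\mathbb F=\mathbb Q$.

\begin{lemma}\label{type}
On each side, $A(x)\asymp x^\beta|\log x|^\kappa$ as $x\to0$, where $0\le\beta\in\mathbb F$ and $\kappa\in\{0,1\}$. If $\beta=0$ then $\kappa=0$.
\end{lemma}

\begin{proof}
By the Preparation Theorem of van den Dries and Speissegger \cite{DS}, the rectangle $(0,s_0)\times[0,L]$ is a finite union of cells on each of which $a\asymp b(x)|y-\theta(x)|^e$, where $b\ge0$ and $\theta$ are definable and $e\in\mathbb F$. We may assume that $y-\theta(x)$ has constant sign on each open cell, so that $|y-\theta(x)|$ ranges over an interval $(t_1(x),t_2(x))$. The contribution of the cell to $A$ is comparable to $b(x)\int_{t_1}^{t_2}t^e\,dt$. A positive definable germ is comparable to a power of $x$ with exponent in $\mathbb F$. So a nonzero contribution is comparable to such a power, multiplied by $|\log x|$ when $e=-1$ and $t_2/t_1\to\infty$. The restrictions on $\beta$ and $\kappa$ hold because $A$ is bounded.
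\end{proof}

We call $(\beta,\kappa)$ the \emph{type} of the side. Of two sides, the \emph{softer} one is that for which $x^\beta|\log x|^\kappa$ is smaller near $0$.

\begin{remark}
The exponent $\beta$ is the order of the function $V$ in the proof of Lemma \ref{structure}. Thus it is the least value of $q+\mu$ over the horns $|y-\theta(x)|<cx^\mu$, $\mu\ge0$, on which $a\gs x^q$. The exponents $q$ and $\mu$ play the roles of the order and the width of an arc in \cite{BFGG}, with the width measured along the geodesic.
\end{remark}

\begin{theorem}\label{rates}
Let $a$ be a damping definable in a polynomially bounded o-minimal structure.
\begin{enumerate}
\item Suppose that there is a strip. Take the softer side of each strip, and let $(\beta,\kappa)$ be the type of the least soft of these sides. Then
\[
r(t)\asymp t^{-\frac{\beta+2}{\beta+3}}(\log t)^{\frac\kappa{\beta+3}} .
\]
\item Suppose that there are gaps but no strips, and that the softest side has type $(\beta,\kappa)$ with $\beta>0$. Then
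\[
r(t)\asymp t^{-\frac{\beta+2}\beta}(\log t)^{-\frac{2\kappa}\beta} .
\]
\item In all other cases the energy decays exponentially.
\end{enumerate}
\end{theorem}

\begin{proof}
By Definition \ref{lengths}, a side of type $(\beta,\kappa)$ has $d\asymp\de\asymp(\la\log^\kappa\la)^{-1/(\beta+2)}$. So $\rho_I\asymp\de_I^{-1}$ for a strip, and $\rho_I\asymp\de_I^2$ for any other gap. In case (3) we have $\rho\asymp1/\la$. It remains to apply Theorems \ref{main} and \ref{semigroup}.
\end{proof}

\begin{example}
Let $a$ be the characteristic function of a convex polygon, small enough to leave a strip. The two sides of any strip correspond to two parallel supporting lines of the polygon. A side has $\beta=0$ if its line contains an edge, and $\beta=1$ otherwise. So $r(t)\asymp t^{-2/3}$ if two edges are parallel to the same strip, and $r(t)\asymp t^{-3/4}$ otherwise. For a triangle the rate is always $t^{-3/4}$, even when one edge lies along a strip.
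\end{example}

In the next three examples $M=\R^2/\Z^2$, and $a$ is given on $[-\frac12,\frac12]^2$.

\begin{example}
Let $a$ be the characteristic function of the inscribed disc $x^2+y^2<\frac14$. There are two gaps, both of them single geodesics, and $A(x)\asymp x^{1/2}$ on each side. Hence $r(t)\asymp t^{-5}$.
\end{example}

\begin{example}
Let $a=x^2(x^2+y^2)^{-1/2}$. The only gap is the geodesic $x=0$, and $A(x)\asymp x^2|\log x|$ on each side. Hence $r(t)\asymp(t^2\log t)^{-1}$. Thus logarithms occur even for Lipschitz semialgebraic dampings.
\end{example}

\begin{example}
Let $a=\exp(-|x|^{-p})$, where $p>0$. This damping is definable in the real exponential field, so Theorem \ref{main} applies. We have $\sigma(x)\asymp x^{p+1}$, $d\asymp(\log\la)^{-1/p}$ and $\de\asymp d^{p+1}$. Therefore $\rho\asymp(\log\la)^{1-2/p}$ and
\[
r(t)\asymp t^{-1}(\log t)^{1-2/p} .
\]
The rate is exactly $1/t$ for $p=2$. For $p>2$ it is slower than $1/t$, although $a$ vanishes on one geodesic only.
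\end{example}

\section{Partially rectangular domains}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain containing a rectangle $\Pi=(0,l)\times(0,h)$ whose horizontal sides lie in $\partial\Omega$. The stadium is an example. Let $a\ge0$ be bounded and measurable on $\Omega$, and definable on $\Pi$. As in \cite{BH}, we assume that $a\ge c>0$ outside $[\eta,l-\eta]\times(0,h)$, for some $\eta>0$. Even reflection of $a|_\Pi$ in $y$ defines a damping on the torus $(\R/l\Z)\times(\R/2h\Z)$, all of whose gaps are vertical. Let $\rho$ be the corresponding function in Theorem \ref{main}.

\begin{theorem}
Both estimates of Theorem \ref{main} hold for the operator $P_\la$ on $\Omega$ with the Dirichlet boundary condition.
\end{theorem}

\begin{proof}
Let $P_\la u=f$ on $\Omega$, so that $\la\|a^{1/2}u\|^2\le\|f\|\,\|u\|$. Let $\chi(x)\in C_c^\infty(0,l)$ be equal to $1$ near $[\eta,l-\eta]$, regarded as a function on $\Pi$ and extended by zero to $\Omega$. We test the equation against $u$ multiplied by the square of a cutoff in $x$, supported where $a\ge c$. This gives $\|\chi'\nabla u\|\ls\la\|a^{1/2}u\|+\la^{-1}\|f\|$. The commutator $[\Delta,\chi]u$ is supported where $a\ge c$, so it can be included in the term $(\la a)^{1/2}g$. Thus the odd reflections of $\chi u$ and $\chi f$ satisfy \eqref{eq} on the torus, with
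\[
D\ls(\|f\|\,\|u\|)^{1/2}+\la^{-3/2}\|f\| .
\]
Also $\|(1-\chi)u\|^2\ls\la^{-1}\|f\|\,\|u\|$. The upper bound now follows from Proposition \ref{apriori}.

Applying $P_\la$ to $\chi(x)\sin ky$, with $k\in(\pi/h)\Z$ and $k=\la+O(1)$, we get $R\gs1/\la$. The functions $f=\phi(x)\sin ky$ in the proof of Theorem \ref{main} are odd in $y$, and $\chi f=f$ for large $\la$. We solve $P_\la u=f$ on $\Omega$. The odd reflection of $\chi u$ then satisfies \eqref{eq} and \eqref{test}, and these are the only properties of the solution used in the proof of the lower bound.
\end{proof}

\begin{thebibliography}{BFGG}

\bibitem[AK]{AK} B.~Achammer, P.~Kleinhenz, \emph{Optimal decay for waves damped by superellipses}, arXiv:2606.06166.

\bibitem[AL]{AL} N.~Anantharaman, M.~L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S.~Nonnenmacher, Anal. PDE 7 (2014), 159--214.

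\bibitem[BD]{BD} C.~Batty, T.~Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. 8 (2008).

\bibitem[BFGG]{BFGG} L.~Birbrair, A.~Fernandes, A.~Gabrielov, V.~Grandjean, \emph{Lipschitz contact equivalence of function germs in $\R^2$}, arXiv:1406.2559.

\bibitem[BT]{BT} A.~Borichev, Y.~Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. 347 (2010), 455--478.

\bibitem[BG]{BG} N.~Burq, P.~G\'erard, \emph{Stabilization of wave equations on the torus with rough dampings}, Pure Appl. Anal. 2 (2020).

\bibitem[BH]{BH} N.~Burq, M.~Hitrik, \emph{Energy decay for damped wave equations on partially rectangular domains}, Math. Res. Lett. 14 (2007).

\bibitem[DK]{DK} K.~Datchev, P.~Kleinhenz, \emph{Sharp polynomial decay rates for the damped wave equation with H\"older-like damping}, Proc. Amer. Math. Soc. 148 (2020).

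\bibitem[DKP]{DKP} K.~Datchev, P.~Kleinhenz, A.~Prouff, \emph{Geometry of wave damping on the torus}, arXiv:2509.05239.

\bibitem[D]{D} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[DS]{DS} L.~van den Dries, P.~Speissegger, \emph{O-minimal preparation theorems}, in: Model theory and applications, Quad. Mat. 11 (2002).

\bibitem[K1]{K1} P.~Kleinhenz, \emph{Stabilization rates for the damped wave equation with H\"older-regular damping}, Comm. Math. Phys. 369 (2019).

\bibitem[K2]{K2} P.~Kleinhenz, \emph{Sharp energy decay rates for the damped wave equation on the torus via non-polynomial derivative bound conditions}, arXiv:2502.09745.

\bibitem[LL]{LL} M.~L\'eautaud, N.~Lerner, \emph{Energy decay for a locally undamped wave equation}, Ann. Fac. Sci. Toulouse Math. 26 (2017).

\bibitem[RSS]{RSS} J.~Rozendaal, D.~Seifert, R.~Stahn, \emph{Optimal rates of decay for operator semigroups on Hilbert spaces}, Adv. Math. 346 (2019), 359--388.

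\bibitem[St]{St} R.~Stahn, \emph{Optimal decay rate for the wave equation on a square with constant damping on a strip}, Z. Angew. Math. Phys. 68 (2017).

\bibitem[Su]{Su} C.~Sun, \emph{Sharp decay rate for the damped wave equation with convex-shaped damping}, Int. Math. Res. Not. (2023), arXiv:2106.11782.

\bibitem[Z]{Z} M.~Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
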